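\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bu}{\mathbf u}
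\newcommand{\sd}{\mathsf d}
\newcommand{\se}{\mathsf e}
\newcommand{\sT}{\mathsf T}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title{Testing linear-invariant properties over finite rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix a finite ring $R$ and a finite $R$-module $M$. We consider properties of colorings of $M^n$ that are invariant under $\GL_n(R)$, and prove three results.
\begin{enumerate}
\item Such a property has an oblivious tester with one-sided error if and only if it is semi hereditary.
\item It has a proximity oblivious tester if and only if it is locally characterized.
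\item The distance to any hereditary property can be estimated with a bounded number of queries.
\end{enumerate}
Tidor and Zhao proved the first two statements when $R=M=\F_p$ is a prime field. The new cases include all other finite fields, the groups $(\Z/m\Z)^n$, and functions of several vector variables. We also show that the underlying induced removal lemma fails for arithmetic progressions in cyclic groups. Thus it does not extend to all abelian groups, as Fox, Tidor, and Zhao had conjectured.

The proof uses no inverse theorem for the Gowers norms. We repair a coloring by sampling from a limit object, and we reduce the existence of a suitable sample to the local testability of codes over compact groups.
\end{abstract}

\maketitle

\section{Introduction}

A property tester reads a bounded random part of a large object and must decide whether the object has a given property or is far from having it. The first example was the linearity test of Blum, Luby, and Rubinfeld \cite{BLR93}. Kaufman and Sudan \cite{KS08} traced the testability of such algebraic properties to their invariance under linear maps. Bhattacharyya, Grigorescu, and Shapira \cite{BGS15} then conjectured an exact description of the linear-invariant properties that can be tested with one-sided error. Tidor and Zhao \cite{TZ19} proved this conjecture for colorings of $\F_p^n$, where $p$ is a fixed prime.

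Three natural settings lie outside their theorem: colorings of $\F_q^n$ for a prime power $q$, colorings of $(\Z/m\Z)^n$, and colorings of $k$-tuples of vectors. In this paper we treat all three at once.

Fix a finite ring $R$ with $1\ne0$, not necessarily commutative, a finite module $M$, and a finite set $\cS$ of colors. All modules are left $R$-modules. We identify $M^n$ with $\Hom(R^n,M)$ and call $f\colon M^n\to\cS$ a \emph{coloring of dimension $n$}. For $T\in\Hom(R^n,R^d)$ define
\[f|_T\colon M^d\to\cS,\qquad f|_T(x):=f(xT).\]
When $T$ is surjective we call $f|_T$ a \emph{restriction} of $f$. For $R=M=\F_q$ these are the restrictions to linear subspaces. For $R=M=\Z/m\Z$ they are the restrictions to subgroups isomorphic to $(\Z/m\Z)^d$. For $R=\F_q$ and $M=\F_q^k$, a coloring is a function on $V^k$ with $V=\F_q^n$, and we restrict it to $U^k$ for subspaces $U\le V$.

A \emph{property} $\cP$ is a set of colorings. It is \emph{linear-invariant} if it is closed under $f\mapsto f|_T$ for invertible $T$, and \emph{hereditary} if it is closed under all restrictions. Write $\dist(f,\cP)$ for the least fraction of values of $f$ that must be changed to reach $\cP$, taken to be $1$ if $\cP$ has no member of that dimension. We say that $f$ is \emph{$\epsilon$-far} from $\cP$ if $\dist(f,\cP)>\epsilon$, and \emph{$\epsilon$-close} otherwise.

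Given $\epsilon>0$, an \emph{oblivious tester} chooses $d=d(\epsilon)$ and receives a uniformly random $d$-dimensional restriction of $f$, or $f$ itself if $n<d$. It is told nothing else. We call $\cP$ \emph{testable} if some such tester always accepts members of $\cP$ and rejects $\epsilon$-far colorings with probability at least $\delta(\epsilon)>0$. We call $\cP$ \emph{proximity oblivious-testable} (PO-testable) if the tester can be chosen independently of $\epsilon$.

\begin{defn}
A linear-invariant property $\cP$ is \emph{semi hereditary} if it is contained in a hereditary property $\cQ$ such that, for every $\epsilon>0$, all members of $\cQ$ of sufficiently large dimension are $\epsilon$-close to $\cP$. It is \emph{locally characterized} if, for some $d$, a coloring of dimension at least $d$ lies in $\cP$ exactly when all its $d$-dimensional restrictions do.
\end{defn}

The following three theorems hold for all $R$, $M$, and $\cS$ as above. The first two specialize to the main results of \cite{TZ19} when $R=M=\F_p$.

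\begin{thm}\label{main}
A linear-invariant property of colorings of $M^n$ is testable if and only if it is semi hereditary.
\end{thm}

\begin{thm}\label{main-PO}
A linear-invariant property of colorings of $M^n$ is PO-testable if and only if it is locally characterized.
\end{thm}

\begin{thm}\label{main-est}
For every hereditary property $\cP$ and $\epsilon>0$ there exists $d_0$ such that, for all $n\ge d\ge d_0$ and all $f\colon M^n\to\cS$,
\[\left|\dist(f,\cP)-\E_T\dist(f|_T,\cP)\right|\le\epsilon,\]
where $T\colon R^n\to R^d$ is a uniformly random surjection.
\end{thm}

It is natural to ask whether $R$ can be replaced by $\Z$. Fox, Tidor, and Zhao \cite{FTZ19} conjectured an induced removal lemma for integer patterns in arbitrary abelian groups. They left the formulation open, anticipating exceptions for patterns of infinite complexity and for trivial solutions. These exceptions are not enough.

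\begin{thm}\label{cyclic}
There exist a finite set $\cS$, an integer $k$, and a set of forbidden words in $\cS^k$ with the following property. For $g\colon\Z/N\Z\to\cS$, let $\Delta(g)$ be the fraction of pairs $(y,d)$ for which $(g(y+jd))_{0\le j<k}$ is forbidden. For every $\delta>0$ there exist $c>0$ and infinitely many $N$ for which some $f\colon\Z/N\Z\to\cS$ has $\Delta(f)\le\delta$, while every $g$ that differs from $f$ in at most $N/20$ places has $\Delta(g)\ge c$.
\end{thm}

Progressions are translation-invariant and have finite complexity. Moreover $c$ does not depend on $N$, so it does not help to ignore $o(N^2)$ progressions as trivial.

\begin{rem}
As in \cite{TZ19}, we obtain no effective bounds. The moduli in Theorem~\ref{cyclic} are composite, and we do not decide whether induced removal holds in groups of prime order or in intervals of integers.
\end{rem}

\subsection{Graphs and hypergraphs}

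Alon and Shapira \cite{AS08} showed that hereditary graph properties are testable. R\"odl and Schacht \cite{RS07} extended this to hypergraphs, and Austin and Tao \cite{AT10} to general colored relational structures. Lov\'asz and Szegedy \cite{LS10} found a proof for graphs that is the model for ours (see \cite{ES12} for hypergraphs). One passes to the limit of a sequence of counterexamples and notes that a random sample from the limit has the property. One then shows that some sample is close to a term of the sequence.

\subsection{Arithmetic analogs}

Removal lemmas in which elements are only deleted were deduced from hypergraph removal by Kr\'al', Serra, and Vena \cite{KSV12} and by Shapira \cite{Sha10}. Induced removal was proved for complexity one patterns over $\F_2$ in \cite{BGS15} and over $\F_q$ in \cite{FTZ19}. Affine-invariant properties of bounded complexity over $\F_p$ were treated in \cite{BFHHL13}, and Bhattacharyya and Bhowmick \cite{BB15} extended the locally characterized affine-invariant case to $\F_q$. Tidor and Zhao \cite{TZ19} handled all patterns over $\F_p$. Hatami and Lovett \cite{HL13} proved distance estimation for testable affine-invariant properties over $\F_p$.

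Beyond complexity one, these results on induced patterns rest on the inverse theorem for the Gowers norms. Those norms do not control patterns such as $x,\,x+2y$ over $\Z/4\Z$, or the corner $(x,y),(x+z,y),(x,y+z)$. We therefore need a different method.

\subsection{Our contributions}

\subsubsection{Sampling from the limit}
We show that, up to a small fraction of errors, a late term of a convergent sequence of colorings occurs as a sample from the limit with positive probability. This probability may be extremely small, since a typical sample from a limit of cubic polynomials is an unrelated cubic. A sample satisfies all constraints at once, including those near the origin, so the patching step of \cite{FTZ19,TZ19} is not needed.

To find the sample, we build the limit object as a tower of independent extensions and compact group extensions, in the manner of Furstenberg \cite{Fur77} and Zimmer \cite{Zim76}. We then match the given coloring one level at a time.

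\subsubsection{Group codes}
At a compact group extension, the available choices form a coset of a group code. We prove that every linear-invariant code over a compact Lie group is locally testable, in any number of variables (Theorem~\ref{stable}). Related results are known for linear codes in one variable \cite{KS08} and for partial difference equations \cite{Aus13}.

\medskip
Section~\ref{sec-patterns} states the removal lemma and the sampling theorem, and Section~\ref{sec-prelim} sets up the limit. Sections~\ref{sec-codes} and~\ref{sec-ext} treat codes and extensions. The theorems are proved in Sections~\ref{sec-removal}--\ref{sec-cyclic}.

\section{Colored patterns and removal lemmas}\label{sec-patterns}

\begin{defn}
A \textbf{colored pattern} $H$ in $\ell$ variables is a map $\psi\colon D\to\cS$ with $D\subseteq M^\ell$. An \textbf{$H$-instance} in $f\colon M^n\to\cS$ is a map $T\in\Hom(R^n,R^\ell)$ such that $f|_T$ agrees with $\psi$ on $D$. It is \textbf{generic} if $T$ is surjective. The \textbf{$H$-density} in $f$ is the fraction of all $T$ that are $H$-instances.
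\end{defn}

When $R=M$ is a field, $T$ is an $\ell$-tuple of vectors, $D$ is a system of linear forms, and generic means linearly independent.

\begin{thm}[Removal lemma]\label{removal}
Let $\cH$ be any set of colored patterns and let $\epsilon>0$. There exist a finite set $\cH_\epsilon\subseteq\cH$ and $\delta>0$ such that every coloring with $H$-density at most $\delta$ for all $H\in\cH_\epsilon$ is $\epsilon$-close to a coloring with no generic $H$-instance for any $H\in\cH$.
\end{thm}

We deduce this from a statement that mentions no patterns.

\begin{thm}[Sampling theorem]\label{sampling}
Let $f_i\colon M^{n_i}\to\cS$ be colorings with $n_i\to\infty$, and let $\epsilon>0$. There exist $i$ and a coloring $g$ that is $\epsilon$-close to $f_i$ and satisfies
\[\limsup_{j\to\infty}\ \Pr_{T\in\Hom(R^{n_j},R^{n_i})}\big(f_j|_T=g\big)>0.\]
\end{thm}

\section{Preliminaries on the limit space}\label{sec-prelim}

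\subsection{The infinite linear group}

Let $W:=R^{\mathbb N}$, with coordinate vectors $e_1,e_2,\dots$. Let $\pr_n\colon W\to R^n$ be the projection and $W_n$ its kernel. A submodule of $W$ is \emph{open} if it contains some $W_n$. The letters $K$ and $L$ always denote open submodules, and homomorphisms from $W$ to a finite module $A$ are always assumed to have open kernel. We view $A^n$ as the set of those that factor through $\pr_n$. We write $\Sur$ for sets of surjective homomorphisms.

The group $\Gamma:=\bigcup_n\GL_n(R)$ acts on $W$, and on homomorphisms by $x\mapsto x\gamma$. Let $\Gamma_K$ be the stabilizer of the quotient map $W\to W/K$, and put $\Gamma_K(n):=\Gamma_K\cap\GL_n(R)$. For $v\in R^n\subseteq W$ and $m>n$, the transvection $\tau_{m,v}(w):=w+w_mv$ lies in $\Gamma_K$ whenever $v\in K$.

\begin{lemma}\label{linear}
Let $A$ be a finite module.
\begin{enumerate}[(i)]
\item For $n\ge2|A|$, the group $\GL_n(R)$ is transitive on $\Sur(R^n,A)$.
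\item Let $\pi\in\Sur(A,B)$ and $\xi\in\Sur(R^n,B)$. All but an $o(1)$ fraction of the $x\in A^n$ with $\pi x=\xi$ are surjective as $n\to\infty$, uniformly in $\xi$.
\item If $L\not\supseteq K$, then the $\Gamma_K$-orbit of $L$ is infinite.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By subtracting equal coordinates from one another and permuting, we can move two given surjections to ones supported on disjoint sets of $|A|$ coordinates, say $(x,0)$ and $(0,y)$. The coordinates of each generate $A$, so elementary operations move both to $(x,y)$.

(ii) In the same way we may assume that $\xi$ is supported on $|B|$ coordinates. The other coordinates of $x$ are independent and uniform in $\ker\pi$, so they generate it with probability $1-o(1)$.

(iii) Take a finitely supported $v\in K\setminus L$. For large $m$, the submodule $\tau_{m,v}^{-1}L$ contains every coordinate vector of large index except $e_m$.
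\end{proof}

\subsection{Ultraproducts}

Fix a sequence $n_i\to\infty$ and a nonprincipal ultrafilter $\cU$. For sequences indexed by $i$, limits and $o(1)$ are taken along $\cU$. For a finite module $A$, let $X_A:=\prod_\cU A^{n_i}$ with its Loeb measure. We use the following standard facts; see for example \cite{ES12}. Fubini's theorem holds for Loeb measures. If $Z$ is a compact metric space, then the ultralimit of functions $b_i\colon A^{n_i}\to Z$ is measurable, and we call it \emph{internal}. Every measurable $b\colon X_A\to Z$ agrees almost everywhere with such an ultralimit. We call $(b_i)$ a \emph{lifting} of $b$, and we have $\int\Psi(b)=\lim\E\Psi(b_i)$ for continuous $\Psi$.

Let $\Omega:=\prod_\cU W^{n_i}$, with the Loeb measure coming from Haar measure. A homomorphism $x\colon W\to A$ sends $\omega\in\Omega$ to $x\omega\in X_A$, and this preserves measure when $x$ is surjective. Let $\Sigma_K$ be the $\sigma$-algebra pulled back from $X_{W/K}$, and equip $\Omega$ with the join of all $\Sigma_K$. We work modulo null sets. A function on $\Omega$ has \emph{arity $m$} if it is $\Sigma_{W_m}$-measurable, in which case we also view it as a function on $X_{R^m}$.

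The group $\Gamma$ acts on $\Omega$, and so do the translations $\sT_h\phi(\omega):=\phi(\omega+h)$. Put $H_K:=\prod_\cU K^{n_i}\le\Omega$, with its own Loeb measure. Note that $H_K+H_L=H_{K+L}$.

\begin{lemma}\label{invariant}
For $\phi\in L^2(\Omega)$, being $\Sigma_K$-measurable, being $H_K$-invariant, and being $\Gamma_K$-invariant are equivalent.
\end{lemma}

\begin{proof}
The first condition clearly implies the others. Let $\phi'$ have arity $n$, where $W_n\subseteq K$. List the elements of $\pr_nK$ as $v_1,\dots,v_s$ and put $\gamma:=\prod_a\tau_{n+a,v_a}\in\Gamma_K$. Then $\pr_n\gamma\omega$ is $\pr_n\omega$ plus an independent uniform element of $\pr_nH_K$. Hence
\[\langle\phi'\circ\gamma,\phi'\rangle=\E_{h\in H_K}\langle\sT_h\phi',\phi'\rangle=\|\E[\phi'|\Sigma_K]\|_2^2.\]
Letting $\phi'\to\phi$, either invariance gives $\|\phi\|_2=\|\E[\phi|\Sigma_K]\|_2$.
\end{proof}

By composing with a countable separating family, the lemma also applies to functions with values in a standard Borel space.

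\subsection{Reproducible functions}

A \emph{factor} is a $\Gamma$-invariant sub-$\sigma$-algebra $\cY$ on $\Omega$. A function $b$ on $X_A$ is \emph{$\cY$-measurable} if $\omega\mapsto b(x\omega)$ is, for one and hence every $x\in\Sur(W,A)$. By Lemma~\ref{invariant}, an operation that commutes with $\Gamma$ takes functions on $X_A$ to functions on $X_A$. This applies to conditional expectations and conditional laws given $\cY$.

\begin{defn}
Let $b$ be a measurable function from $X_A$ to a compact metric space, with lifting $(b_i)$. Put
\[\err_i(b,\omega):=\E_{x\in\Sur(R^{n_i},A)}\dist\big(b(x\omega),b_i(x)\big).\]
A sequence of events $\Lambda_i\subseteq\Omega$ of positive measure \textbf{reproduces} $b$ if $\err_i(b,\omega)=o(1)$ uniformly for $\omega\in\Lambda_i$. We call $b$ \textbf{reproducible} if such events exist, that is, if $\essinf_\omega\err_i(b,\omega)=o(1)$. A factor $\cY$ is \textbf{good} if every $\cY$-measurable $b$ is reproducible.
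\end{defn}

The choice of lifting does not matter. Pulling $b$ back along a surjection $A'\to A$ does not change the error for large $n_i$, so finitely many functions can be combined into one. Thus, if $\cY$ is good, any finite list of $\cY$-measurable functions is reproduced by a single sequence of events, which can be taken in $\cY$.

A \emph{Markov operator} on $L^\infty(\cY)$ is a positive linear operator that fixes the constant $1$.

\begin{lemma}\label{markov}
Let $\cY$ be a factor. Suppose that for every $\epsilon>0$ and every bounded $\cY$-measurable $c\colon X_A\to\R^s$ there is a Markov operator $Q$ on $L^\infty(\cY)$, commuting with $\Gamma$, such that $\|Qc-c\|_1<\epsilon$ and $Qc$ is reproducible. Then $\cY$ is good. In particular, the join of a directed family of good factors is good.
\end{lemma}

\begin{proof}
By uniform approximation it suffices to reproduce functions $c$ with finitely many values. We may take these values to be the standard basis vectors of $\R^s$. The fraction of agreements is $\Phi(\omega):=\E_x\langle c(x\omega),c_i(x)\rangle$, and
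\[\esssup\Phi\ge\esssup Q\Phi=\esssup_\omega\E_x\langle Qc(x\omega),c_i(x)\rangle\ge\int\langle Qc,c\rangle-o(1)\ge1-\epsilon-o(1).\]
For the last assertion, let $Q$ be conditional expectation onto a member of the family.
\end{proof}

Our goal is to show that the whole $\sigma$-algebra of $\Omega$ is good.

\section{Group codes}\label{sec-codes}

This section does not use ultraproducts, and $o(1)$ refers to $n\to\infty$. Fix $K$, and let $\xi\colon W\to B:=W/K$ be the quotient map.

\begin{defn}
An \textbf{index set} $J$ is a $\Gamma_K$-invariant subset of a finite disjoint union of sets $\Sur(W,F)$, where each $F$ is a finite free module. It is \textbf{based} if $\ker x\subseteq K$ for all $x\in J$. Let $J(n)$ consist of the $x\in J$ that factor through $\pr_n$.

Let $G$ be a compact Lie group, possibly finite, with a bi-invariant metric. For $g\in G^J$ write $g^\gamma(x):=g(x\gamma)$. A \textbf{code at $K$} is a closed $\Gamma_K$-invariant subgroup $\cC\le G^J$. It is based if $J$ is. Let $\cC(n)$ be its projection to $G^{J(n)}$. The \textbf{$m$-windows} of $g\in G^{J(n)}$ are the elements $g^\gamma|_{J(m)}$ with $\gamma\in\Gamma_K(n)$.
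\end{defn}

\subsection{Codes are locally characterized}

The next argument is that of Aichinger, Mayr, and McKenzie \cite{AMM14}, with a compact Lie group in place of a finite algebra. For abelian groups it is a form of the Noetherianity theorems of \cite{PS17,SS17}.

\begin{lemma}\label{local}
For every code $\cC$ there exists $m$ such that, for all $n\ge m$, an element of $G^{J(n)}$ lies in $\cC(n)$ if and only if all its $m$-windows lie in $\cC(m)$. Moreover, every descending chain of codes in $G^J$ stabilizes.
\end{lemma}

\begin{proof}
Fix $k$ with $W_k\subseteq K$. An element of $J(n)$ is a word of length $n$ over a finite alphabet, labeled by its part of the disjoint union. Order $J(n)$ by label and then lexicographically. For $x\in J(n)$ and $x'\in J(n')$, write $x\preceq x'$ if the labels and the first $k$ letters agree, and the rest of $x'$ arises from the rest of $x$ by inserting letters, each after its first occurrence there.

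We use two facts from \cite[Lemmas 3.2 and 3.4]{AMM14}. First, $\preceq$ is a well partial order, so every infinite sequence has an increasing subsequence. Second, if $x\preceq x'$, consider the substitution that fills each inserted position with a copy of the entry at the position of that first occurrence. It sends $x$ to $x'$ and words below $x$ to words below $x'$. This substitution has the form $y\mapsto y\gamma$ with $\gamma\in\Gamma_K(n')$.

For a closed subgroup $\cD\le G^{J(n)}$ put
\[\cD[x]:=\{g(x):g\in\cD,\ g(y)=1\text{ for all }y<x\}\le G.\]
If $\cD\subsetneq\cD'$, then $\cD[x]\subsetneq\cD'[x]$ for some $x$. Let $\cC^m(n)\supseteq\cC(n)$ consist of the elements whose $m$-windows all lie in $\cC(m)$. If the first assertion fails, then for every $m$ there are $N_m\ge m$ and $x_m\in J(N_m)$ with $\cC(N_m)[x_m]\subsetneq\cC^m(N_m)[x_m]$. Pass to a subsequence on which $x_m\preceq x_{m'}$ and $N_m\le m'$ whenever $m<m'$. The substitution gives
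\[\cC^{m'}(N_{m'})[x_{m'}]\subseteq\cC(N_m)[x_m]\subsetneq\cC^m(N_m)[x_m].\]
This is impossible, since a compact Lie group has no infinite strictly descending chain of closed subgroups.

Finally, let the codes $\cC_t$ decrease to $\cC$, and choose $m$ for $\cC$. By compactness the groups $\cC_t(m)$ decrease to $\cC(m)$. Hence $\cC_t(m)=\cC(m)$ for large $t$, and then $\cC_t=\cC$.
\end{proof}

\begin{lemma}\label{finite}
Let $\cC$ be a code and let $\phi$ be a bounded random element of $L^2(\cC)$ whose law is $\Gamma_K$-invariant. Then for some $n$, almost surely $\phi$ factors through $\cC(n)$.
\end{lemma}

\begin{proof}
Let $\phi_\pi$ be the component of $\phi$ at an irreducible representation $\pi$ of $\cC$. The numbers $\E\|\phi_\pi\|_2^2$ are summable and constant on $\Gamma_K$-orbits, so they vanish unless $\pi$ has a finite orbit. The common kernel of finitely many finite orbits is a code. By Lemma~\ref{local}, finitely many of these representations therefore have the same common kernel as all of them. Each one factors through some $\cC(n)$, since unitary groups have no small subgroups.
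\end{proof}

\subsection{Real coefficients and smoothing}

For the rest of this section all index sets are based. A \emph{module over $B$} is a module with a surjection onto $B$, and maps over $B$ are those that commute with these surjections. Each orbit of $J$ is the set of all surjections $W\to F$ over $B$, for some free module $F$ over $B$. There are finitely many orbits. By Lemma~\ref{linear}(i), for large $n$ the group $\Gamma_K(n)$ is transitive on the part of each orbit in $J(n)$.

Let $\partial\colon\R[J']\to\R[J]$ be a $\Gamma_K$-equivariant linear map between the spaces of finite formal sums. Since $\partial x$ is fixed by $\Gamma_{\ker x}$, Lemma~\ref{linear}(iii) shows that on each orbit
\begin{equation}\label{boundary}
\partial x=\sum_\rho c_\rho\,(\rho x),
\end{equation}
for fixed coefficients $c_\rho$ and surjections $\rho$ over $B$. Write $\sd\beta(x):=\sum_\rho c_\rho\beta(\rho x)$ for the transpose, which maps $\R^{J(n)}$ to $\R^{J'(n)}$.

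\begin{lemma}\label{real}
There exist a constant $C$ and a $\Gamma_K$-invariant centered Gaussian measure on $\R^J$ such that the following hold for all large $n$.
\begin{enumerate}[(i)]
\item Every $\zeta\in\sd(\R^{J(n)})$ equals $\sd\beta$ for some $\beta$ with $\|\beta\|_\infty\le C\|\zeta\|_\infty$.
\item The projection of the Gaussian measure to $\R^{J(n)}$ has support $\ker\sd$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a finite module $A$ over $B$, let $Y_A$ be the set of all maps $R^n\to A$ over $B$, surjective or not. Replace each orbit of $J(n)$ and $J'(n)$ by the corresponding $Y_F$, and extend $\sd$ by the same formula.

Let $A$ run over the finitely many isomorphism classes of quotients over $B$ of these modules $F$. Let $\Pi_A$ be the set of surjections $F\to A$ over $B$, where $F$ runs over the orbits of $J$. Given functions $u_A\colon Y_A\to\R^{\Pi_A}$, define
\[[u](x):=\sum_A\ \sum_{\pi\colon F\to A}u_A(\pi x)_\pi\qquad(x\in Y_F),\]
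and use the same notation for $J'$. Then $\sd[u]=[(\sd_Au_A)_A]$ for matrices $\sd_A$ that do not depend on $n$.

Every function has a canonical representation of this kind. For a submodule $N\subseteq\ker(F\to B)$, let $P_N$ average functions on $Y_F$ over cosets of $N^n$. These projections satisfy $P_NP_{N'}=P_{N+N'}$. Define $\beta_N$ by M\"obius inversion from $P_N\beta=\sum_{N'\supseteq N}\beta_{N'}$. Then $\beta=\sum_N\beta_N$ is the unique decomposition in which $\beta_N$ is fixed by $P_N$ and killed by $P_{N'}$ for all $N'\not\subseteq N$. Put
\[\widehat\beta_A(\pi x)_\pi:=\beta_{\ker\pi}(x)/|\Aut_BA|.\]
Then $[\widehat\beta]=\beta$. The decomposition commutes with pullback along surjections, so $(\widehat{\sd\beta})_A=\sd_A\widehat\beta_A$.

Choose matrices $\se_A$ with $\sd_A\se_A\sd_A=\sd_A$, and put $\se\zeta:=[(\se_A\widehat\zeta_A)_A]$. Then $\beta-\se\sd\beta=[u]$, where each $u_A$ takes values in $\ker\sd_A$. In particular $\sd\se\sd=\sd$. The value $\se\zeta(x)$ is a fixed linear combination of averages of $\zeta$ over sets $\{x':\pi'x'=\pi x\}$, with $\pi$ and $\pi'$ surjective. If $x$ is surjective, then so are all but an $o(1)$ fraction of these $x'$, by Lemma~\ref{linear}(ii). Hence, if we extend $\beta\in\R^{J(n)}$ by zero and take all norms over surjections only, then for large $n$
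\[\|\se\sd\beta\|_\infty\le C'\|\sd\beta\|_\infty+\tfrac12\|\beta\|_\infty.\]
Applying this to a solution of $\sd\beta=\zeta$ of least norm proves (i).

The same bound shows that $\beta\mapsto\beta-\se\sd\beta$ is an injective, hence bijective, self-map of $\ker\sd\subseteq\R^{J(n)}$. So this kernel consists exactly of the functions $[u]$ with $u_A$ valued in $\ker\sd_A$. For (ii), take $[u]$ where the values $u_A(y)$, for all surjections $y\colon W\to A$ over $B$, are independent standard Gaussians in $\ker\sd_A$.
\end{proof}

\begin{lemma}\label{smooth}
Every based code $\cC$ carries $\Gamma_K$-invariant probability measures $\sigma_1,\sigma_2,\dots$ that converge weakly to the point mass at $1$, and whose projections to each $\cC(n)$ are absolutely continuous with respect to Haar measure.
\end{lemma}

\begin{proof}
Take $m$ from Lemma~\ref{local}, large enough that $W_m\subseteq K$. The Lie algebra of $\cC(n)$ consists of the elements whose $m$-windows lie in the Lie algebra of $\cC(m)$. It is therefore the kernel of an operator $\sd$ as above, defined on $\dim G$ copies of $J$, with $J'$ a union of copies of the orbit of $\pr_m$. Let $\Xi$ be the Gaussian from Lemma~\ref{real}, and let $\sigma_t$ be the law of $\exp(\Xi/t)$. The exponential map of $\cC(n)$ is analytic and is a local diffeomorphism at $0$. So it is a local diffeomorphism almost everywhere, and it preserves absolute continuity.
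\end{proof}

\subsection{Codes are locally testable}

The distance between two elements of $G^{J(n)}$ is the sum, over the orbits of $J$, of the average distance between their values on that orbit. For $\T:=\R/\Z$ we write $\|\beta\|$ for the distance from $\beta\in\T^{J(n)}$ to $0$.

\begin{defn}
A sequence of elements $g\in G^{J(n)}$, with $n\to\infty$, is an \textbf{almost codeword} of $\cC$ if, for each fixed $m$, a random $m$-window of $g$ has expected distance $o(1)$ from $\cC(m)$. The code $\cC$ is \textbf{stable} if every almost codeword is within $o(1)$ of $\cC(n)$.

The code is \textbf{$(\epsilon,m)$-stable} if, for all $n\ge m$, every $g\in G^{J(n)}$ whose random $m$-window has expected distance less than $1/m$ from $\cC(m)$ is within $\epsilon$ of $\cC(n)$.
\end{defn}

By averaging, the expected distance of a random $m$-window from $\cC(m)$ is nondecreasing in $m$ for large $m$. It follows that a stable code is $(\epsilon,m)$-stable for each $\epsilon$ and all large $m$.

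\begin{thm}\label{stable}
Every based code is stable.
\end{thm}

The main case is $G=\T$, which we prove in a homological form. A \emph{resolution} is a complex $\cdots\to\Z[J_1]\to\Z[J_0]$ of equivariant maps $\partial$ that is exact at $\Z[J_t]$ for all $t\ge1$.

By Pontryagin duality, Lemma~\ref{local} says the following. For every $\Gamma_K$-submodule $N\subseteq\Z[J]$ there exists $m$ such that $N\cap\Z[J(n)]$ is generated by the $\Gamma_K(n)$-translates of $N\cap\Z[J(m)]$, for all $n\ge m$. This has two consequences. First, $N$ is an equivariant image of $\Z[J']$, where $J'$ consists of finitely many copies of the orbit of $\pr_m$. By iterating, we obtain a resolution with $J_0=J$ and $\partial\Z[J_1]=N$. Second, for any resolution and any fixed $t\ge1$, the complex $\Z[J_\bullet(n)]$ is exact at $t$ for all large $n$. The same then holds for the cochain complexes with values in $\R$ or $\T$.

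\begin{prop}\label{cocycle}
Fix a resolution and $t\ge0$. If $\beta\in\T^{J_t(n)}$ satisfies $\|\sd\beta\|=o(1)$, then $\beta$ is within $o(1)$ of a cocycle. If $t\ge1$, it is therefore within $o(1)$ of a coboundary.
\end{prop}

The proof corrects $\beta$ inside links, a familiar idea in high-dimensional expansion \cite{EK16}.

\begin{proof}
We induct on $\max_{x\in J_0}[K:\ker x]$, taken to be $0$ if $J_0$ is empty, for all $K$ and $t$ simultaneously.

\smallskip
\textbf{Base case.} Suppose that $J_0$ is empty, so the complex is exact everywhere. The formulas \eqref{boundary} define a complex with $W\oplus W$ in place of $W$, where $W\oplus W$ maps to $B$ through its first summand. For $x\colon W\to F$ in $J_t$, the elements that factor through $x\oplus\mathrm{id}\colon W\oplus W\to F\oplus W$ span a subcomplex. It is exact, because $F\oplus W\cong W$ over $B$ by Lemma~\ref{linear}(i). By induction on $t$, we can therefore choose a chain $s(x)$ in this subcomplex with $\partial s(x)=x-s(\partial x)$. We do so for one $x$ in each orbit and extend equivariantly.

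In the degrees that concern us, the terms of $s(x)$ have the form $\rho\circ(x\oplus\pr_k)$ for a fixed $k$. For $u\in\Hom(R^n,R^k)$ and $x\in J_t(n)$, let $s_u(x)$ be obtained by replacing $x\oplus\pr_k$ with $(x,u)\colon R^n\to F\oplus R^k$. Put $s_u(x):=0$ if $(x,u)$ is not surjective. Whenever it is surjective,
\[\big(\beta-\sd(\beta\circ s_u)\big)(x)=\sd\beta(s_u(x)).\]
For random $x$ and $u$, Lemma~\ref{linear}(ii) shows that $(x,u)$ is surjective with probability $1-o(1)$, and that each term of $s_u(x)$ is within $o(1)$ of uniform on its orbit. So some $u$ gives $\|\beta-\sd(\beta\circ s_u)\|=o(1)$.

\smallskip
\textbf{Links are resolutions.} For $L\subseteq K$, the \emph{link} of $L$ is $J_t^L:=\{x\in J_t:\ker x\subseteq L\}$. It is a based index set at $L$. By \eqref{boundary}, the elements outside the link span a subcomplex, with quotient $\Z[J^L_\bullet]$. We claim that this quotient is a resolution. It suffices to show that a boundary $z=\partial w$ supported outside the link is the boundary of a chain supported outside the link.

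Let $x_1,\dots,x_r$ be the terms of $z$, and choose finitely supported $v_a\in\ker x_a\setminus L$. Take $n$ so large that $z$, $w$, and the $v_a$ involve only the first $n$ coordinates and $W_n\subseteq L$. The transvections $\tau_a:=\tau_{n+a,v_a}\in\Gamma_K$ commute, and $\tau_a$ fixes $x_a$. Hence $z\prod_a(1-\tau_a)=0$, so $z$ is the boundary of $w-w\prod_a(1-\tau_a)$. Every term of this chain has been acted on by some $\tau_a$, and so vanishes on $e_{n+a}-v_a\notin L$. This proves the claim.

For $L\subsetneq K$, the induction hypothesis thus applies to the link of $L$.

\smallskip
\textbf{Correction in links.} From now on $W_n\subseteq L\subseteq K$. Call $[K:L]$ the \emph{depth} of $L$. By Lemma~\ref{linear}(i), the $L$ of a given depth form boundedly many $\Gamma_K(n)$-orbits, with representatives independent of $n$. So the induction hypothesis holds uniformly over them. Let $\|\cdot\|_L$ be the norm of the restriction to the link of $L$, computed with $\Gamma_L$-orbits. We use the following fact.
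\begin{itemize}
\item[$(*)$] Let $x\colon R^n\to F$ be uniform in an orbit of the link of $L$, and let $\pi\colon F\to A$ be a fixed surjection over $B$. Then $L^+:=L+\ker\pi x$ does not depend on $x$, and the law of $\pi x$ is within $o(1)$ of a $\Gamma_{L^+}(n)$-invariant law.
\end{itemize}
Indeed, let $\eta\colon F\to W/L$ define the orbit. By Lemma~\ref{linear}(ii), $x$ is nearly uniform on a coset of $(\ker\eta)^n$. So $\pi x$ is nearly uniform among the maps with a prescribed reduction modulo $\pi(\ker\eta)$, and the kernel of that reduction is $L^+$.

We show by induction on $j$ that, after changing $\beta$ by $o(1)$, we have $\|\sd\beta\|_L=o(1)$ uniformly over all $L$ of depth at most $j$. For $j=1$ this is the hypothesis. Suppose that it holds for $j-1$. Put $\zeta:=\sd\beta$, and choose $0<\theta=o(1)$ such that $\|\zeta\|_{L'}\le\theta^2$ for all $L'$ of depth less than $j$. Call $L$ \emph{bad} if it has depth $j$ and $\|\zeta\|_L>\theta$. If $L'$ has depth less than $j$, then the average of $\|\zeta\|_L$ over any $\Gamma_{L'}(n)$-orbit of submodules $L\subseteq L'$ of depth $j$ is $O(\|\zeta\|_{L'})$. So only an $o(1)$ fraction of each such orbit is bad.

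Let $L$ be bad, and restrict $\zeta$ to its link. We have $\sd\zeta(x)=0$, and the terms $\zeta(\rho x)$ lost in the restriction are those with $L+\ker\rho x\supsetneq L$. By $(*)$ they are $o(1)$ on average over the link. The induction hypothesis for the link, in degree $t+1$, gives a cochain $\beta_L$ supported on the link with $\|\zeta-\sd\beta_L\|_L=o(1)$. Note that $\sd\beta_L$ is also supported on the link. Replace $\beta$ by $\beta-\sum_{L\text{ bad}}\beta_L$.

To check that the corrections do not interfere, let $L'$ have depth at most $j$, and let $x$ be uniform in an orbit of its link in degree $t$ or $t+1$. Suppose that $x$ lies in the link of a bad $L\ne L'$. Then $L=\ker\pi x$ for one of boundedly many $\pi$, and $L'+L$ has depth less than $j$. By $(*)$ and the rarity of bad submodules, this has probability $o(1)$. The case $L'=K$ in degree $t$ shows that $\beta$ has changed by $o(1)$. Degree $t+1$ gives $\|\sd\beta\|_{L'}=o(1)$, as required.

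\smallskip
\textbf{Conclusion.} Each $x\in J_{t+1}(n)$ is by itself an orbit of the link of $\ker x$. So after boundedly many steps $\|\sd\beta\|_\infty=o(1)$. Lift $\sd\beta$ to a real cochain $\widetilde\zeta$ that is $o(1)$ everywhere. Then $\sd\widetilde\zeta$ is small and integer-valued, so it vanishes. By exactness and Lemma~\ref{real}(i), $\widetilde\zeta=\sd\widetilde\beta$ with $\|\widetilde\beta\|_\infty=o(1)$. Then $\beta-\widetilde\beta$ is a cocycle modulo $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stable}]
First suppose that $G\le\T$. Take a resolution with $J_0=J$ in which $\partial\Z[J_1]$ is the annihilator of $\cC$. For large $n$ the cocycles of degree $0$ form $\cC(n)$, and almost codewords satisfy $\|\sd\beta\|=o(1)$. So Proposition~\ref{cocycle} applies.

Next suppose that $G$ is nonabelian and simple, and that $\cC$ surjects onto each coordinate. We may use an $\Aut(G)$-invariant metric. By Goursat's lemma, $J(n)$ splits into classes such that $\cC(n)$ is defined by equations $g(x')=\alpha_{x,x'}(g(x))$, where $x,x'$ lie in the same class and $\alpha_{x,x'}\in\Aut(G)$. As in the proof of Lemma~\ref{linear}(i), there is a fixed $m$ such that any pair $x,x'$ can be moved into $J(m)$ by $\Gamma_K(n)$. So an almost codeword satisfies these equations up to $o(1)$ on average, under any invariant distribution of pairs. Choose a uniformly random representative of each class, and let its value determine the rest of the class. This gives a codeword at expected distance $o(1)$.

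In general, if some code is unstable, then Lemma~\ref{local} gives an unstable code $\cC$ whose proper subcodes are all stable. Choose $m$ with $W_m\subseteq K$ and $\cC(m)\ne1$. The compact Lie group $\cC(m)$ has a surjection $\chi$ onto a nontrivial group that is either a subgroup of $\T$ or nonabelian and simple. Define a homomorphism on $\cC$ by
\[(\chi_*g)(\pr_m\gamma):=\chi\big(g^\gamma|_{J(m)}\big)\qquad(\gamma\in\Gamma_K).\]
Its image $\cC''$ is a stable code by the first two cases. Its kernel $\cC'$ is stable by minimality.

Let $g$ be an almost codeword of $\cC$. Move each $m$-window of $g$ to a nearest point of $\cC(m)$ and apply $\chi$. The result is an almost codeword of $\cC''$, so it is within $o(1)$ of $\chi_*h$ for some $h\in\cC$. For each fixed $m'$, a random $m'$-window of $gh^{-1}$ is then within $o(1)$, on average, of the subgroup of $\cC(m')$ whose elements have all $m$-windows in $\ker\chi$. By compactness, the projections of these subgroups to any fixed $\cC(m_0)$ decrease to $\cC'(m_0)$ as $m'\to\infty$. Hence $gh^{-1}$ is an almost codeword of $\cC'$. So $g$ is within $o(1)$ of $\cC(n)$, a contradiction.
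\end{proof}

\section{Extensions of good factors}\label{sec-ext}

We return to $\Omega$. Fix a finite module $B$ and let $\cK:=\{K:W/K\cong B\}$. This is a single $\Gamma$-orbit. Throughout this section $\cY$ is a good factor.

Let $\eta\colon F\to B$ be a surjection of finite modules, and let $u$ be a measurable function from $X_F$ to a compact metric space. Put
\[I:=\Sur(W,F),\qquad I_K:=\{x\in I:\ker\eta x=K\},\qquad\bu(\omega):=(u(x\omega))_{x\in I},\qquad\bu_K:=\bu|_{I_K}.\]
Let $\cY[u]$ be the factor generated by $\cY$ and $\bu$, and let $\nu_\omega$ be the conditional law of $\bu$ given $\cY$. We say that $u$ \emph{splits} if the $\bu_K$, for $K\in\cK$, are conditionally independent given $\cY$.

Every $\cY[u]$-measurable function can be written as $\phi(\omega)=\Phi_\omega(\bu(\omega))$, where $\Phi$ is measurable for the product of $\cY$ and the Borel $\sigma$-algebra. Call $\phi$ \emph{fiberwise continuous} if, for almost every $\omega$, the function $\Phi_\omega$ agrees $\nu_\omega$-almost everywhere with a continuous function on the support of $\nu_\omega$.

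\begin{lemma}\label{fiber}
Let $\phi\colon\Omega\to\R^s$ be bounded, $\cY[u]$-measurable, and of arity $k$.
\begin{enumerate}[(i)]
\item If $u$ splits, then $\phi$ is measurable with respect to $\cY$ and the finitely many $\bu_K$ with $K\supseteq W_k$.
\item If $\phi$ is fiberwise continuous, and $(u,b)$ is reproducible for every $\cY$-measurable $b$, then $\phi$ is reproducible.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $P_K$ be conditional expectation given $\cY$ and all $\bu_L$ with $L\ne K$. Since $\phi$ can be approximated using finitely many $\bu_K$, the quantity $\|\phi-P_K\phi\|_2$ exceeds any given $\epsilon>0$ for only finitely many $K$. It is also constant on $\Gamma_{W_k}$-orbits. By Lemma~\ref{linear}(iii), it vanishes unless $K\supseteq W_k$. By conditional independence we may therefore average out all the other $\bu_K$.

(ii) For $m\ge k$ let $w_m:=(\bu|_{I(m)},\phi)$, and let $D_m$ be the support of its conditional law given $\cY$. Then $D_m$ is a $\cY$-measurable function of arity $m$. Its values lie in a compact space of compact sets, with the Hausdorff metric, and $w_m\in D_m$ almost everywhere.

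Fix $\epsilon>0$. Call $D_m$ \emph{thin} if any two of its points whose first components are within $1/m$ in every coordinate have second components within $\epsilon$. By uniform continuity, almost surely $D_m$ is thin for all large $m$. Fix $m$ for which it is thin with probability at least $1-\epsilon$.

Take events that reproduce $u$, $D_m$, and the indicator of thinness, and let $\omega$ lie in the $i$th event. For all but an $\epsilon+o(1)$ fraction of $y\in\Sur(R^{n_i},R^m)$, the set $D_m(y\omega)$ is thin, contains $w_m(y\omega)$, and is within $o(1)$ of the lifted value $w_{m,i}(y)$. Also the first components of $w_m(y\omega)$ and $w_{m,i}(y)$ are within $o(1)$. So $|\phi(y\omega)-\phi_i(y)|\le\epsilon+o(1)$ for these $y$.
\end{proof}

\subsection{Independent extensions}

\begin{prop}\label{noise}
If the $\Sigma_K$, for $K\in\cK$, are conditionally independent given $\cY$, then $\cY\vee\bigvee_{K\in\cK}\Sigma_K$ is good.
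\end{prop}

\begin{proof}
By Lemma~\ref{markov}, it suffices to treat $\cY[u]$ with $F=B$ and $u$ taking finitely many values. Then $u$ splits and each $\bu_K$ takes finitely many values. By Lemma~\ref{fiber}(i), every bounded $\cY[u]$-measurable function of finite arity is fiberwise continuous. So it remains to reproduce $(u,b)$ for a $\cY$-measurable $b$.

The support of the conditional law of $\bu_K$ defines a $\cY$-measurable function on $X_B$, and it contains $\bu_K$ almost surely. Let $\Lambda_i\in\cY$ reproduce this function and $b$. On $\Lambda_i$, for all but an $o(1)$ fraction of the $K\in\cK$ containing $W_{n_i}$, the tuple $(u_i(x))_{x\in I_K}$ has positive conditional probability as a value of $\bu_K$. By conditional independence, all these values occur together with positive conditional probability.
\end{proof}

\subsection{Compact group extensions}

\begin{defn}
Let $\cY$ be a translation-invariant factor. A bounded vector- or matrix-valued function $\phi$ of finite arity is a \textbf{$K$-eigenfunction} over $\cY$ if, for every $h\in H_K$, we have $\sT_h\phi=\rho_h\phi$ for some $\cY$-measurable unitary matrix $\rho_h$.
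\end{defn}

\begin{prop}\label{compact}
Suppose that the good factor $\cY$ is translation-invariant and contains $\Sigma_K$ for all $K\in\cK$. Let $F$ be free and let $u\colon X_F\to\mathrm U(r)$ split. Suppose that $\omega\mapsto u(x\omega)$ is a $K$-eigenfunction whenever $x\in I_K$. Then $\cY[u]$ is good.
\end{prop}

\begin{proof}
\textbf{The conditional law is a coset of a code.} This step is the usual construction of the Mackey group. Let $\nu_{K,\omega}$ be the conditional law of $\bu_K$, and put $\lambda_\omega:=\bu_K(\omega)^{-1}\nu_{K,\omega}$. Translation by $h\in H_K$ multiplies both $\bu_K$ and $\nu_{K,\omega}$ on the left by the same $\cY$-measurable element. So $\lambda_\omega$ is $H_K$-invariant. By Lemma~\ref{invariant} it is measurable for $\Sigma_K\subseteq\cY$. Conditioning on $\cY$ gives $\nu_{K,\omega}=g\lambda_\omega$ for $\nu_{K,\omega}$-almost every $g$. Thus $\lambda_\omega$ is invariant under left multiplication by $\lambda_\omega$-almost every element. It is therefore the Haar measure of a closed subgroup $\cC_{K,\omega}\le\mathrm U(r)^{I_K}$.

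Since $\bu(\gamma\omega)=\bu(\omega)^\gamma$, we have
\begin{equation}\label{equivariant}
\cC_{K,\gamma\omega}=(\cC_{\gamma^{-1}K,\omega})^\gamma\qquad(\gamma\in\Gamma).
\end{equation}
For $\gamma\in\Gamma_K$ the left side equals $\cC_{K,\omega}$, so $\cC_{K,\omega}$ is a based code at $K$. Since $u$ splits, $\nu_\omega$ is Haar measure on the coset $\bu(\omega)\cC_\omega$, where $\cC_\omega:=\prod_{K\in\cK}\cC_{K,\omega}$.

\smallskip
\textbf{Reproducing $u$.} Fix $K\in\cK$, a $\cY$-measurable $b$, and $\epsilon>0$. Being $(\epsilon,m)$-stable is a closed condition on a code, in the Hausdorff topology. By Theorem~\ref{stable}, we can choose $m$ with $W_m\subseteq K$ such that $\cC_{K,\omega}$ is $(\epsilon,m)$-stable with probability at least $1-\epsilon$. Let $D(\omega):=\bu(\omega)|_{I_K(m)}\,\cC_{K,\omega}(m)$. This is the support of a conditional law, so it is $\cY$-measurable of arity $m$.

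Let $\Lambda_i\in\cY$ reproduce $b$, $D$, and the indicator of $(\epsilon,m)$-stability. For $\omega\in\Lambda_i$ put
\[g(x):=u(x\omega)^{-1}u_i(x)\qquad(x\in I(n_i)).\]
Let $\gamma\in\GL_{n_i}(R)$ be uniformly random. On average, the tuple $(u_i(x\gamma))_{x\in I_K(m)}$ is within $o(1)$ of $D_i(\pr_m\gamma)$, and hence of $D(\gamma\omega)$. Equivalently, $g^\gamma|_{I_K(m)}$ is within $o(1)$ of $\cC_{K,\gamma\omega}(m)$ on average.

Replacing $\gamma$ by $\gamma'\gamma$, with $\gamma'\in\Gamma_K(n_i)$, runs through the $m$-windows of $g^\gamma|_{I_K(n_i)}$ and does not change the code. So for all but an $\epsilon+o(1)$ fraction of $\gamma$, the element $g^\gamma|_{I_K(n_i)}$ is within $\epsilon$ of $\cC_{K,\gamma\omega}(n_i)$. The sets $I_{\gamma^{-1}K}(n_i)$ partition $I(n_i)$ into equal parts, and $\cC_\omega$ is a product. By \eqref{equivariant}, some point of $\bu(\omega)\cC_\omega$ therefore has average distance $O(\epsilon)+o(1)$ from $u_i$ on $I(n_i)$. Every neighborhood of this point has positive conditional probability. As $\Lambda_i\in\cY$ and $\epsilon$ is arbitrary, $(u,b)$ is reproducible.

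\smallskip
\textbf{Smoothing.} The conditions in Lemma~\ref{smooth} define a Borel relation between a code $\cC$ and a sequence of measures. By the Jankov--von Neumann theorem \cite[Theorem 18.1]{Kec95}, a Borel relation with nonempty sections has a universally measurable selection. Let $\sigma_t(\cC)$ be one.

For $L\in\cK$, the elements $\gamma$ with $\gamma^{-1}K=L$ form finitely many cosets $\Gamma_K\gamma$. Transport $\sigma_t(\cC_{K,\gamma\omega})$ to $\cC_{L,\omega}$ using \eqref{equivariant}. The result depends only on the coset. Average it over the cosets, and take the product over $L$. This gives a $\cY$-measurable, $\Gamma$-equivariant probability measure $\sigma_{t,\omega}$ on $\cC_\omega$. Define
\[Q_t\phi(\omega):=\int\Phi_\omega(\bu(\omega)g)\,d\sigma_{t,\omega}(g).\]
Since $\nu_\omega$ is invariant under right multiplication by $\cC_\omega$, this is a well-defined Markov operator on $L^\infty(\cY[u])$. It commutes with $\Gamma$. Also $Q_t\phi\to\phi$ in $L^1$, by continuity of translation on compact groups and dominated convergence. By Lemmas~\ref{markov} and~\ref{fiber}(ii), it remains to show that $Q_t\phi$ is fiberwise continuous when $\phi$ has finite arity $k$.

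By Lemma~\ref{fiber}(i), the function $\phi_\omega(g):=\Phi_\omega(\bu(\omega)g)$ can be viewed as an element of $L^2(\cC^0_\omega)$, where $\cC^0_\omega:=\prod_{L\supseteq W_k}\cC_{L,\omega}$. For $\gamma\in\Gamma_{W_k}$ we have
\[\cC^0_{\gamma\omega}=\cC^0_\omega=(\cC^0_\omega)^\gamma\qquad\text{and}\qquad\phi_{\gamma\omega}(g^\gamma)=\phi_\omega(g).\]
Thus $\cC^0_\omega$ is a code at $W_k$, not necessarily based, and conditional on this code the law of $\phi_\omega$ is $\Gamma_{W_k}$-invariant. By Lemma~\ref{finite}, almost surely $\phi_\omega$ factors through some $\cC^0_\omega(n)$. On that group $\sigma_{t,\omega}$ has an integrable density. The convolution of a bounded function with an integrable one is continuous, which completes the proof.
\end{proof}

\section{Proof of the removal lemma}\label{sec-removal}

We now show that these two kinds of extension exhaust $\Omega$. We keep the notation $B$ and $\cK$.

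\begin{defn}
Let $\cY$ be a translation-invariant factor. It is \textbf{$K$-mixing} if, for all bounded $\phi,\psi$ of finite arity with $\E[\phi|\cY]=0$,
\begin{equation}\label{mixing}
\E[\,\overline\phi\cdot\sT_h\psi\,|\,\cY]=0\qquad\text{for almost every }h\in H_K.
\end{equation}
Let $\cE_K$ be the $\sigma$-algebra generated by $\cY$ and all $K$-eigenfunctions over $\cY$ with values in a unitary group.
\end{defn}

Note that $\Sigma_K\subseteq\cE_K$. Also, a $K$-mixing factor contains $\Sigma_K$: apply \eqref{mixing} to $\phi=\psi=c-\E[c|\cY]$ for a bounded $\Sigma_K$-measurable $c$.

\subsection{Independence}

The next lemma uses the principle that structure along two subgroups gives structure along their sum, as in the concatenation theorems of Tao and Ziegler \cite{TZ16}.

\begin{lemma}\label{independent}
Let $\cY$ be a translation-invariant factor that is $L$-mixing for every $L$ with $[W:L]<|B|$. Then the $\cE_K$, for $K\in\cK$, are conditionally independent given $\cY$.
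\end{lemma}

\begin{proof}
Columns, conjugates, tensor products, and translates of $K$-eigenfunctions are $K$-eigenfunctions. So is $\phi-\E[\phi|\cY]$ whenever $\phi$ is. It therefore suffices to prove the following. If $K_1,\dots,K_s\in\cK$ are distinct, each $\phi_t$ is a vector-valued $K_t$-eigenfunction, and $\E[\phi_1|\cY]=0$, then $\E[\phi_1\otimes\dots\otimes\phi_s|\cY]=0$.

We induct on $s$, the case $s=1$ being trivial. Since $K_1+K_s$ has index less than $|B|$, we have $\E[\sT_h\phi_1\otimes\overline{\phi_1}|\cY]=0$ for almost every $h\in H_{K_1}+H_{K_s}$. The eigenfunction equation shows that this condition is unchanged when an element of $H_{K_1}$ is added to $h$. So it holds for almost every $h\in H_{K_s}$.

Put $\Phi:=\phi_1\otimes\dots\otimes\phi_{s-1}$. The induction hypothesis, applied to the functions $\sT_h\phi_t\otimes\overline{\phi_t}$, gives $\E[\sT_h\Phi\otimes\overline\Phi|\cY]=0$ for these $h$. Choose $h_1,h_2,\dots\in H_{K_s}$ such that this holds for every difference $h_a-h_b$ with $a\ne b$. For a bounded $\cY$-measurable tensor $y$, translating by $h_a$ gives
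\[\E\langle\Phi\otimes\phi_s,y\rangle=\E\langle\sT_{h_a}\Phi\otimes\phi_s,y_a\rangle,\]
where the $y_a$ are $\cY$-measurable and uniformly bounded. The contractions of $\sT_{h_a}\Phi$ with $\overline{y_a}$ are uniformly bounded and pairwise orthogonal. By Bessel's inequality the right side tends to $0$, so the left side is $0$.
\end{proof}

\subsection{Finding eigenfunctions}

An \emph{internal family} is the set of all ultralimits of sequences $y_i\in\cD_i$, where each $\cD_i$ is a nonempty set of functions from $(R^m)^{n_i}$ to the unit disc and $m$ is fixed. Call a translation-invariant factor \emph{definable} if it is generated by countably many internal families. The translates and $\Gamma$-images of an internal family form countably many internal families. Definability is preserved by countable joins and by adjoining all $\Sigma_K$ with $K\in\cK$.

The following spectral argument adapts one of Szegedy \cite{Sze12}.

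\begin{lemma}\label{spectral}
Let $\cY$ be a definable factor containing $\Sigma_K$ for all $K\in\cK$. There is a definable factor $\cY^+$ with $\cY\subseteq\cY^+\subseteq\bigvee_{K\in\cK}\cE_K$ such that \eqref{mixing} holds for all $K\in\cK$ and all bounded $\phi,\psi$ of finite arity with $\E[\phi|\cY^+]=0$.
\end{lemma}

\begin{proof}
Add the constants to the list of generating families of $\cY$, and close the list under products, conjugation, and multiplication by unit scalars. It remains countable, and its members span a dense subspace of $L^2(\cY)$.

Take a family $\cD$ on the list and $K\in\cK$. Take $m$ at least the arity of $\cD$ with $W_m\subseteq K$, and put $X:=X_{R^m}$ and $H:=\pr_mH_K$. A \emph{dual function} is a function
\[(\kappa\psi)(z):=\E_{h\in H}\,\kappa(z,h)\psi(z+h)\qquad(z\in X),\]
where $\kappa$ and $\psi$ are internal and bounded by $1$, and $\kappa_i(\cdot,h)\in\cD_i$ for all $i$ and $h$. The dual functions form countably many internal families. Let $\cY^+$ be generated by $\cY$ and their translates and $\Gamma$-images.

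Suppose that $\E[\phi|\cY^+]=0$. We may assume that $\phi$ and $\psi$ are internal, bounded by $1$, and of arity $m$. Choosing each $\kappa_i(\cdot,h)$ to nearly maximize the correlation, with the right phase, gives
\[\E_{h\in H}\sup_{y\in\cD}\left|\E[\overline\phi\,y\,\sT_h\psi]\right|=\E[\overline\phi\cdot\kappa\psi]=0.\]
As there are countably many $\cD$, this proves \eqref{mixing}.

The $\sigma$-algebra $\bigvee_K\cE_K$ is invariant under $\Gamma$ and under translations. So it remains to show that a dual function $\kappa\psi$ is $\cE_K$-measurable. Call a bounded kernel on $X\times H$ \emph{admissible} if it is $\cY$-measurable in $z$ for every $h$. By translation invariance and Fubini's theorem, internal admissible kernels are closed under adjoints and composition.

At each finite stage, diagonalize the operator $S:=\kappa\kappa^*$ on each coset of $H$. Let its eigenvalues be $\lambda_1\ge\lambda_2\ge\dots\ge0$, with orthonormal eigenvectors $v_1,v_2,\dots$. Then $\sum_a\lambda_a\le1$ and $\lambda_a|v_a|\le1$. For $r\ge0$ and rationals $0<t'<t$, let $Y\in\Sigma_K$ be the ultraproduct of the unions of cosets on which $\lambda_r>t$ and $\lambda_{r+1}<t'$, where $\lambda_0:=\infty$. For every $\epsilon>0$, the countably many sets $Y$ with $t<\epsilon$ cover $X$. On each coset in $Y$, the function $\kappa\psi$ is within $\sqrt t$ in $L^2$ of its projection onto $v_1,\dots,v_r$. The coefficients of this projection are $\Sigma_K$-measurable. So it suffices to show that the row vector $v:=1_Y\cdot(v_1,\dots,v_r)$ is $\cE_K$-measurable.

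On $Y$ the projection equals $S\,q(S)\,S$, for a continuous function $q$ that vanishes below $t'$ and equals $\lambda^{-2}$ for $\lambda\ge t$. Approximating $q$ uniformly by polynomials approximates the kernel of this operator uniformly. Since $Y\in\cY$, it follows that the kernel $v(z)v(z+h)^*$ is admissible. Hence all inner products between the vectors $v(z+h)$, for $h\in H$, are $\cY$-measurable functions of $z$.

Choose a countable set of $h\in H$ that maximizes the expected dimension of the span of the vectors $v(z+h)$. On $Y$ we have $\E_h\,v(z+h)^*v(z+h)=1$. So by Fubini's theorem this span is $\C^r$ for almost every $z\in Y$, since otherwise one more $h$ would increase the expectation. Apply the Gram--Schmidt process to these vectors, skipping dependent ones. Let $U(z)\in\mathrm U(r)$ have the resulting rows, and put $U:=1$ outside $Y$. The coefficients in this process are $\cY$-measurable. Therefore $U(z+h)U(z)^*$ and $v(z)U(z)^*$ are $\cY$-measurable, for every $h\in H$. Thus $U$ is a $K$-eigenfunction, and $v=(vU^*)U$ is $\cE_K$-measurable.
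\end{proof}

\subsection{Completing the proof}

\begin{thm}\label{all}
Every measurable function from some $X_A$ to a compact metric space is reproducible.
\end{thm}

\begin{proof}
We prove the following by induction on $j\ge0$: every good definable factor is contained in a good definable factor that is $K$-mixing whenever $[W:K]\le j$. This suffices, since the trivial factor is good and a $K$-mixing factor contains $\Sigma_K$. The case $j=0$ is empty.

Assume the claim for $j-1$. We may suppose that modules of size $j$ exist. Let $B_1,B_2,\dots$ list each of their isomorphism classes infinitely often. Starting from a good definable factor $\cY_0$, construct $\cY_t$ from $\cY_{t-1}$ in three steps, with $B=B_t$.
\begin{enumerate}
\item Enlarge the factor using the induction hypothesis, and then adjoin all $\Sigma_K$ with $K\in\cK$. The result is good by Lemma~\ref{independent} and Proposition~\ref{noise}.
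\item Enlarge it again using the induction hypothesis, and call the result $\cY_t'$.
\item Put $\cY_t:=(\cY_t')^+$, as in Lemma~\ref{spectral}.
\end{enumerate}

To see that $\cY_t$ is good, fix $K\in\cK$. A unitary $K$-eigenfunction over $\cY'_t$ is a function $u$ on $X_F$, where $F=R^m$ maps onto $W/K\cong B$. It splits by Lemma~\ref{independent}, so $\cY_t'[u]$ is good by Proposition~\ref{compact}. These factors form a directed family, by taking block diagonal sums. Their join is $\bigvee_{L\in\cK}\cE_L$, which contains $\cY_t$ and is good by Lemma~\ref{markov}.

The join $\cY$ of all the $\cY_t$ is good and definable. Let $\E[\phi|\cY]=0$ and $[W:K]\le j$. By step (2) or step (3), there are infinitely many $t$ for which \eqref{mixing} holds with $\cY_t'$ in place of $\cY$. Martingale convergence gives \eqref{mixing} for $\cY$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sampling}]
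Let $f\colon X_M\to\cS$ be the ultralimit of the $f_i$. For $\omega\in\Omega$, define a coloring $f_\omega$ of $\bigcup_nM^n$ by $f_\omega(x):=f(x\omega)$. For every coloring $g$ of dimension $n$,
\[\Pr_\omega\big(f_\omega|_{M^n}=g\big)=\lim_{j\to\cU}\ \Pr_{T\in\Hom(R^{n_j},R^n)}\big(f_j|_T=g\big).\]
All but an $o(1)$ fraction of the elements of $M^{n_i}$ are surjective. So by Theorem~\ref{all}, for some $i$ the coloring $f_\omega|_{M^{n_i}}$ is $\epsilon$-close to $f_i$ with positive probability. It takes finitely many values, and one of them is the required $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{removal}]
There are countably many patterns. If the theorem fails, there are colorings $f_i$ in which each $H\in\cH$ has density tending to $0$, but which are $\epsilon$-far from every coloring without generic instances. Their dimensions tend to infinity, since a coloring that recurs infinitely often would have no instances.

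Take $g$ from Theorem~\ref{sampling}. It has a generic $H$-instance $T'$ for some $H\in\cH$. For uniformly random $T$, the map $T'T$ is uniformly random, and it is an $H$-instance in $f_j$ whenever $f_j|_T=g$. So the $H$-density in $f_j$ does not tend to $0$, a contradiction.
\end{proof}

\section{Proof of the property testing results}\label{sec-testing}

\begin{proof}[Proof of Theorem~\ref{main-est}]
We may assume that $\cP$ has members of every dimension, since otherwise both distances equal $1$ for large $d$. Restricting a nearest member of $\cP$ shows that $\E_T\dist(f|_T,\cP)\le\dist(f,\cP)+o(1)$ as $d\to\infty$.

Suppose that the reverse inequality fails. Then there are $n_i\ge d_i\to\infty$ and colorings $f_i$ of dimension $n_i$ such that, for $d_i$-dimensional restrictions,
\[\alpha:=\lim\E_T\dist(f_i|_T,\cP)<\lim\dist(f_i,\cP).\]
Pair $f_i|_T$ with a uniformly random nearest member of $\cP$. The law of this pair is $\GL_{d_i}(R)$-invariant. Its limit along $\cU$ is the law of a $\Gamma$-invariant random pair $(\mathbf f,\mathbf g)$ of colorings of $\bigcup_nM^n$. Here $\mathbf f$ has the law of the coloring $f_\omega$ defined above. Almost surely $\mathbf g|_{M^n}\in\cP$ for all $n$, and $\Pr(\mathbf f(x)\ne\mathbf g(x))=\alpha$ for surjective $x$.

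By Lemma~\ref{invariant} there is a function $b\colon X_M\to[0,1]$, of mean $\alpha$, such that
\[\Pr\big(\mathbf f(x)\ne\mathbf g(x)\,\big|\,\mathbf f=f_\omega\big)=b(x\omega)\qquad(x\in\Sur(W,M)).\]
By Theorem~\ref{all}, the pair $(f,b)$ is reproducible. Its error depends only on $f_\omega$, so we may regard the reproducing events as events for $\mathbf f$. Conditional on the $i$th event, $\mathbf f|_{M^{n_i}}$ is $o(1)$-close to $f_i$, and its expected distance from $\mathbf g|_{M^{n_i}}$ is $\E b_i+o(1)=\alpha+o(1)$. Hence $\dist(f_i,\cP)\le\alpha+o(1)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The forward direction is as in \cite{BGS15}. Suppose that $\cP$ is testable, and let $\cQ$ be the set of restrictions of members of $\cP$. Then $\cQ$ is hereditary. If $f\in\cQ$ has dimension at least $d(\epsilon)$, then anything the tester sees in $f$ can also be seen in a member of $\cP$. So $f$ is always accepted, and it is $\epsilon$-close to $\cP$.

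Conversely, let $\cP$ be semi hereditary, with $\cQ$ as in the definition. Choose $d$ so large that Theorem~\ref{main-est} holds for $\cQ$ with error $\epsilon/4$, and that members of $\cQ$ of dimension at least $d$ are $\epsilon/2$-close to $\cP$. If the tester receives a coloring of dimension less than $d$, it checks membership in $\cP$. Otherwise it checks membership in $\cQ$. Members of $\cP$ are always accepted. If $f$ has dimension at least $d$ and is $\epsilon$-far from $\cP$, then it is $\epsilon/2$-far from $\cQ$. So it is rejected with probability at least $\E_T\dist(f|_T,\cQ)\ge\epsilon/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-PO}]
Suppose that $\cP$ has a PO-tester that reads $d$-dimensional restrictions. A coloring of dimension at least $d$ lies in $\cP$ exactly when each of its $d$-dimensional restrictions is accepted with probability $1$. Applying this also to the restrictions themselves shows that $\cP$ is locally characterized.

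Conversely, let $\cP$ be locally characterized in dimension $d$, and let the tester accept when the coloring it receives lies in $\cP$. Suppose that $\epsilon$-far colorings $f_i$ are rejected with probability tending to $0$. Each is rejected with positive probability, so their dimensions tend to infinity, and we may assume that all are at least $d$. Take $g$ from Theorem~\ref{sampling}. Each $d$-dimensional restriction of $g$ occurs as a random restriction of $f_j$ with probability not tending to $0$, so it lies in $\cP$. Hence $g\in\cP$, a contradiction.
\end{proof}

\section{Failure of removal in cyclic groups}\label{sec-cyclic}

The construction adapts the $p$-adic Sudoku rule of Greenfeld and Tao \cite{GT24,GT23}. The rule forces structure at every $p$-adic scale, while a finite group has only finitely many scales.

\begin{proof}[Proof of Theorem~\ref{cyclic}]
Let $p:=101$, $\cS:=\F_p^\times$, and $k:=p^2$. Write $\bar y$ for $y$ modulo $p$, and $\lambda(a)$ for the last nonzero base-$p$ digit of a nonzero integer $a$. Thus $\lambda(p^ta)=\bar a$ when $p\nmid a$. Call a word $(w_j)_{0\le j<k}$ \emph{legal} if there are integers $a,b$, not both divisible by $p$, such that
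\[w_j=\lambda(a+jb)\qquad\text{whenever }p^2\nmid a+jb.\]
All other words are forbidden.

Fix $n\ge2$ with $p^{2-2n}\le\delta$, and let $N:=p^nq$ for a prime $q>p^2$. Put $f(y):=\lambda(y)$ if $p^n\nmid y$, and $f(y):=1$ otherwise. Dividing $y$ and $d$ by their largest common power of $p$ shows that the progression $(y+jd)_j$ is legal unless $p^{n-1}$ divides both. So $\Delta(f)\le\delta$.

Suppose that no $c>0$ works for all $q$. Then there is a sequence of primes $q$ and colorings $g$, each $1/20$-close to the corresponding $f$, with $\Delta(g)=o(1)$. Call a coloring $h$ \emph{aligned} if $h(y)=\bar y$ for at least $90\%$ of all $y$. Each $g$ is aligned. We claim that if $h$ is aligned and $\Delta(h)=o(1)$, then
\[h'(y):=h(p(y-s))\]
is aligned for some integer $s$. Note that $\Delta(h')\le p^2\Delta(h)=o(1)$. So applying the claim $n$ times gives an aligned coloring with period $q$. This is impossible, because $y,y+q,\dots,y+(p-1)q$ have distinct residues modulo $p$.

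To prove the claim, fix $y$ and choose $d$ at random. For $0<j<k$ with $p\nmid j$, the point $y+jd$ is uniform. Hence with probability at least $1/2$ we have $h(y+jd)=\overline{y+jd}$ for more than half of all $j$. Suppose that such a progression is legal, with parameters $a,b$. Then $h(y+jd)=\overline{a+jb}$ outside at most one residue class of $j$. The affine functions $\overline{a+jb}$ and $\overline{y+jd}$ of $j$ thus agree on more than one residue class, so they coincide. Taking $j=0$ gives $h(y)=\bar y$ if $\bar y\ne0$. Since $\Delta(h)=o(1)$, this conclusion holds for all but an $o(1)$ fraction of the $y$ with $\bar y\ne0$.

Consequently, for all but an $o(1)$ fraction of the pairs $(y,d)$ with $\bar d\ne0$, the progression $(py+jd)_j$ is legal and has $h(py+jd)=\overline{jd}$ whenever $p\nmid j$. Its parameters then satisfy $p\mid a$ and $\bar b=\bar d$. Taking $j=pi$ gives
\[h(p(y+id))=\overline{a/p+id}\qquad\text{for all but one }i\in\{0,\dots,p-1\}.\]
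So the function $\sigma(y):=h(py)-\bar y$ takes the same value at $p-1$ of the $p$ points $y+id$. For $i\ne i'$, the pair $(y+id,y+i'd)$ is uniform among pairs with distinct residues modulo $p$. Hence $\sigma$ takes equal values at two independent random points with probability at least
\[(1-1/p)(1-2/p)-o(1)>0.9.\]
Some value $\bar s$ of $\sigma$ therefore has density more than $0.9$, and $h'$ is aligned for this $s$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMM14} E. Aichinger, P. Mayr, and R. McKenzie, \emph{On the number of finite algebraic structures}, J. Eur. Math. Soc. \textbf{16} (2014), 1673--1686; arXiv:1103.2265.

\bibitem{AS08} N. Alon and A. Shapira, \emph{A characterization of the (natural) graph properties testable with one-sided error}, SIAM J. Comput. \textbf{37} (2008), 1703--1727.

\bibitem{Aus13} T. Austin, \emph{Partial difference equations over compact Abelian groups, I: modules of solutions}, arXiv:1305.7269.

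\bibitem{AT10} T. Austin and T. Tao, \emph{Testability and repair of hereditary hypergraph properties}, Random Structures Algorithms \textbf{36} (2010), 373--463.

\bibitem{BB15} A. Bhattacharyya and A. Bhowmick, \emph{Using higher-order Fourier analysis over general fields}, arXiv:1505.00619.

\bibitem{BFHHL13} A. Bhattacharyya, E. Fischer, H. Hatami, P. Hatami, and S. Lovett, \emph{Every locally characterized affine-invariant property is testable}, STOC 2013, 429--435.

\bibitem{BGS15} A. Bhattacharyya, E. Grigorescu, and A. Shapira, \emph{A unified framework for testing linear-invariant properties}, Random Structures Algorithms \textbf{46} (2015), 232--260.

\bibitem{BLR93} M. Blum, M. Luby, and R. Rubinfeld, \emph{Self-testing/correcting with applications to numerical problems}, J. Comput. System Sci. \textbf{47} (1993), 549--595.

\bibitem{ES12} G. Elek and B. Szegedy, \emph{A measure-theoretic approach to the theory of dense hypergraphs}, Adv. Math. \textbf{231} (2012), 1731--1772.

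\bibitem{EK16} S. Evra and T. Kaufman, \emph{Bounded degree cosystolic expanders of every dimension}, STOC 2016, 36--48.

\bibitem{FTZ19} J. Fox, J. Tidor, and Y. Zhao, \emph{Induced arithmetic removal: complexity 1 patterns over finite fields}, arXiv:1911.03427.

\bibitem{Fur77} H. Furstenberg, \emph{Ergodic behavior of diagonal measures and a theorem of Szemer\'edi on arithmetic progressions}, J. Analyse Math. \textbf{31} (1977), 204--256.

\bibitem{GT24} R. Greenfeld and T. Tao, \emph{A counterexample to the periodic tiling conjecture}, Ann. of Math. (2) \textbf{200} (2024), 301--363.

\bibitem{GT23} R. Greenfeld and T. Tao, \emph{Undecidability of translational monotilings}, arXiv:2309.09504.

\bibitem{HL13} H. Hatami and S. Lovett, \emph{Estimating the distance from testable affine-invariant properties}, FOCS 2013; arXiv:1306.0649.

\bibitem{KS08} T. Kaufman and M. Sudan, \emph{Algebraic property testing: the role of invariance}, STOC 2008, 403--412.

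\bibitem{Kec95} A. S. Kechris, \emph{Classical descriptive set theory}, Springer, 1995.

\bibitem{KSV12} D. Kr\'al', O. Serra, and L. Vena, \emph{A removal lemma for systems of linear equations over finite fields}, Israel J. Math. \textbf{187} (2012), 193--207.

\bibitem{LS10} L. Lov\'asz and B. Szegedy, \emph{Testing properties of graphs and functions}, Israel J. Math. \textbf{178} (2010), 113--156.

\bibitem{PS17} A. Putman and S. V. Sam, \emph{Representation stability and finite linear groups}, Duke Math. J. \textbf{166} (2017), 2521--2598.

\bibitem{RS07} V. R\"odl and M. Schacht, \emph{Property testing in hypergraphs and the removal lemma}, STOC 2007, 488--495.

\bibitem{SS17} S. V. Sam and A. Snowden, \emph{Gr\"obner methods for representations of combinatorial categories}, J. Amer. Math. Soc. \textbf{30} (2017), 159--203.

\bibitem{Sha10} A. Shapira, \emph{A proof of Green's conjecture regarding the removal properties of sets of linear equations}, J. Lond. Math. Soc. (2) \textbf{81} (2010), 355--373.

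\bibitem{Sze12} B. Szegedy, \emph{On higher order Fourier analysis}, arXiv:1203.2260.

\bibitem{TZ16} T. Tao and T. Ziegler, \emph{Concatenation theorems for anti-Gowers-uniform functions and Host--Kra characteristic factors}, Discrete Anal. (2016), Paper No. 13.

\bibitem{TZ19} J. Tidor and Y. Zhao, \emph{Testing linear-invariant properties}, arXiv:1911.06793.

\bibitem{Zim76} R. J. Zimmer, \emph{Extensions of ergodic group actions}, Illinois J. Math. \textbf{20} (1976), 373--409.

\end{thebibliography}
\end{document}
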